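\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,bm}
\usepackage[margin=24truemm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{mainthm}{Main Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\qmzv}{\mathsf{qMZV}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sK}{\mathsf{K}}
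\newcommand{\bk}{\bm{k}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\tr}{tr}

\title[Equivariant integrals and multiple $q$-zeta values]{Equivariant Integrals over Hilbert Schemes\\ and Okounkov's Multiple $q$-Zeta Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Okounkov conjectured that the normalized generating series of equivariant tautological integrals over the Hilbert schemes of points of a surface are multiple $q$-zeta values whose indices contain no $1$, and he predicted their weight and parity. We prove this conjecture. The essential case is the affine plane with three independent equivariant parameters, for which we prove a stronger statement in $K$-theory. The proof uses a shuffle algebra with poles to construct $q$-difference equations that become scalar at infinity. The solutions of such equations are Bradley--Zhao sums, from which the index $1$ can be removed.
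\end{abstract}

\maketitle

\section{Introduction}

This paper proves a conjecture of Okounkov \cite[Conjecture 2]{O} relating Hilbert schemes of points on surfaces to $q$-analogues of multiple zeta values. The conjecture was posed for quasi-projective surfaces with a group action. It is known for projective surfaces with numerically trivial canonical class, and it is known for all projective surfaces if Okounkov's algebra of $q$-series is replaced by a larger one. We first show that tautological averages in the equivariant $K$-theory of the Hilbert schemes of $\CC^2$ expand in Okounkov's algebra (Main Theorem~\ref{main:K}). From this we deduce the conjecture as it was posed, including its assertions on weight and parity (Main Theorem~\ref{main:H}). The main tools are a criterion for the solution of a $q$-difference equation to lie in Okounkov's algebra (Theorem~\ref{thm:criterion}) and a decomposition theorem for a shuffle algebra with poles (Theorem~\ref{thm:decomposition}).

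\subsection{Multiple $q$-zeta values}

For $k\ge2$ put $f_k(x)\coloneqq x^{k/2}/(1-x)^k$ if $k$ is even, and $f_k(x)\coloneqq x^{(k-1)/2}(1+x)/(1-x)^k$ if $k$ is odd. For an index $\bk=(k_1,\dots,k_r)$ with all $k_i\ge2$, Okounkov's multiple $q$-zeta value of weight $|\bk|=k_1+\dots+k_r$ is
\[
 Z(\bk)\coloneqq\sum_{n_1>\dots>n_r>0}f_{k_1}(q^{n_1})\cdots f_{k_r}(q^{n_r}),\qquad Z(\varnothing)\coloneqq1 .
\]
These series span an algebra $\qmzv\subset\QQ[[q]]$, which contains the quasimodular forms. We write
\[
 \qmzv_{\le d}\coloneqq\Span_\QQ\{Z(\bk)\mid |\bk|\le d\},\qquad
 \qmzv_{(d)}\coloneqq\Span_\QQ\{Z(\bk)\mid |\bk|=d,d-2,d-4,\dots\}.
\]
The algebra $\qmzv$ lies in the algebra $\mathcal{Z}_q$ of Bachmann and K\"uhn \cite{BK}, in which the index $1$ is also allowed. Hirose, Maesaka and Watanabe \cite{HMW} proved that $\qmzv$ contains the multiple $q$-zeta values of Bradley and Zhao.

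\subsection{Hilbert schemes of points}

Let $S$ be a smooth quasi-projective complex surface. Let $G$ be a connected reductive group acting on $S$, not necessarily faithfully, such that the fixed locus of a maximal torus is proper. An equivariant line bundle $L$ gives a tautological bundle $L^{[n]}$ on the Hilbert scheme $S^{[n]}$. An equivariant line bundle $\cM$ gives the twisted tangent bundle $\mathcal{T}(\cM)$, whose fiber at an ideal $\mathcal{I}$ is $\chi(\cM)-\chi(\mathcal{I},\mathcal{I}\otimes\cM)$. For equivariant line bundles $L_1,\dots,L_N$, define
\[
 \big\langle \ch_{d_1}^{L_1}\cdots\ch_{d_N}^{L_N}\big\rangle\coloneqq\sum_{n\ge0}q^n\int_{S^{[n]}}\ch_{d_1}(L_1^{[n]})\cdots\ch_{d_N}(L_N^{[n]})\,c_{2n}(\mathcal{T}(\cM))\in H_G^*(\mathrm{pt})_{\mathrm{loc}}[[q]],
\]
and set $\langle f\rangle'\coloneqq\langle f\rangle/\langle1\rangle$.

\begin{conj}[{\cite[Conjecture 2]{O}}]\label{conj}
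For a characteristic class $f$ of $L^{[n]}$, the series $\langle f\rangle'$ is a multiple $q$-zeta value of the same weight as $f$, where $\ch_d$ has weight $d+2$. If $L=K_S^{1/2}$, it also has the same parity as this weight.
\end{conj}

Here the weight refers to the filtration $\qmzv_{\le d}$. Carlsson and Okounkov \cite{CO} computed $\langle1\rangle$ and $\langle\ch_1\rangle'$. Further partial results are due to Qin and Yu \cite{QY} and to Alhwaimel and Qin \cite{AQ1,AQ2}. The series are quasimodular when the canonical class vanishes. See \cite{C,Z} for the plane with opposite torus weights, and \cite{ACCX,HM,WZ} for projective surfaces with numerically trivial canonical class. For an arbitrary projective surface, Mozgovoy \cite{M} recently proved that the series lie in $\mathcal{Z}_q$.

A non-equivariant integral over $S$ only sees classes of degree two. On the equivariant plane all degrees contribute, and the plane determines the answer for every surface.

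\subsection{The first main theorem}

For a partition $\lambda$, let $a$ and $l$ denote the arm and leg lengths of a box, and define
\[
 \mathsf{w}_\lambda\coloneqq\prod_{\square\in\lambda}\frac{(1-uq_1^{a+1}q_2^{-l})(1-uq_1^{-a}q_2^{l+1})}{u\,(1-q_1^{a+1}q_2^{-l})(1-q_1^{-a}q_2^{l+1})},\qquad
 \langle f\rangle_u\coloneqq\frac{\sum_\lambda q^{|\lambda|}\mathsf{w}_\lambda f(\lambda)}{\sum_\lambda q^{|\lambda|}\mathsf{w}_\lambda}.
\]
This is the $K$-theoretic version of $\langle f\rangle'$ for $S=\CC^2$. For $j\ge1$, the $j$-th Adams operation of the universal ideal at the origin has the character
\begin{equation}\label{eq:D}
 D_j(\lambda)\coloneqq1-(1-q_1^j)(1-q_2^j)\sum_{(i,c)\in\lambda}q_1^{j(c-1)}q_2^{j(i-1)}=(1-q_2^j)\sum_{i\ge1}q_1^{j\lambda_i}q_2^{j(i-1)} .
\end{equation}
For a partition $\mu$ we write $D_\mu\coloneqq D_{\mu_1}D_{\mu_2}\cdots$.

\begin{mainthm}\label{main:K}
Put $q_1=e^{ht_1}$, $q_2=e^{ht_2}$ and $u=e^{hm}$. For every partition $\mu$ and every $d\ge0$, the coefficient of $h^d$ in $\langle D_\mu\rangle_u$ lies in $\qmzv_{(d)}\otimes\QQ(t_1,t_2)[m]$.
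\end{mainthm}

\begin{ex}\label{ex:D1}
For $\mu=(1)$ there is a product formula (cf.\ \cite{CRV} and Example~\ref{ex:one}),
\[
 \langle D_1\rangle_u=\prod_{n\ge1}\frac{(1-u^{-1}q^n)(1-uq_1q_2q^n)}{(1-q_1q^n)(1-q_2q^n)} .
\]
The $n$-th factor tends to $1$ both as $q^n\to0$ and as $q^n\to\infty$. For this reason the index $1$ does not occur in its expansion.
\end{ex}

In general we replace this product by ordered products of matrices. For $u=(q_1q_2)^{-\kappa}$, a chain of $\kappa+1$ difference equations connects $\langle\,\cdot\,\rangle_u$ with the uniform average $\langle\,\cdot\,\rangle_1$. They are of the quantum Knizhnik--Zamolodchikov type (cf.\ \cite{AO}). The main point is that each of them has an invariant subspace on which it is scalar at infinity.

\subsection{The second main theorem}

Taking leading terms and using the method of Ellingsrud, G\"ottsche and Lehn \cite{EGL}, we obtain the following.

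\begin{mainthm}\label{main:H}
Conjecture~\ref{conj} is true. More precisely, let $S,G,\cM,L_1,\dots,L_N$ be as above, and let $d=\sum_i(d_i+2)$.
\begin{enumerate}[\rm(i)]
\item The series $\langle \ch_{d_1}^{L_1}\cdots\ch_{d_N}^{L_N}\rangle'$ lies in $\qmzv_{\le d}\otimes H_G^*(\mathrm{pt})_{\mathrm{loc}}$.
\item If $2c_1(L_i)=c_1(K_S)$ equivariantly for all $i$, then it lies in $\qmzv_{(d)}\otimes H_G^*(\mathrm{pt})_{\mathrm{loc}}$.
\end{enumerate}
\end{mainthm}

\subsection{Organization}
Section~\ref{sec:difference} proves the criterion for difference equations and applies it to the uniform average. Section~\ref{sec:shuffle} constructs the matrices of our difference equations. Main Theorem~\ref{main:K} is proved in Section~\ref{sec:K}, and Main Theorem~\ref{main:H} in Section~\ref{sec:H}.

\section{Difference equations and multiple $q$-zeta values}\label{sec:difference}

\subsection{Weight and parity}

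The \emph{parameters} are $q_1,q_2$ and finitely many auxiliary indeterminates, adjoined when needed. The variable $q$ is not a parameter. Let $\FF$ be the field of rational functions in the parameters, and put $q_0\coloneqq(q_1q_2)^{-1}$. A \emph{monomial} is a Laurent monomial with coefficient $1$.

Let $f$ be a rational function of the parameters and of further variables such as $z,w_1,w_2,\dots$. We denote by $\nu(f)$ its order of vanishing at the point where all these variables equal $1$, and by $\overline f$ the result of inverting all of them. Then $\nu$ is a valuation, and the difference of two distinct monomials has $\nu=1$. Let $\oo\coloneqq\{c\in\FF\mid\nu(c)\ge0\}$.

Substituting $e^{ht_i}$ for the $i$-th parameter embeds $\FF$ in $\KK((h))$, where $\KK=\QQ(t_1,t_2,\dots)$. Under this embedding, $\nu$ is the order in $h$ and the bar is $h\mapsto-h$. We keep track of parity through the following relation, so that we need not assume that $\qmzv$ is $\mathbb{Z}/2$-graded.

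\begin{dfn}
Let $V_d\subset\QQ[[q]]^2$ be spanned by the pairs $\big(Z(\bk),(-1)^{d-|\bk|}Z(\bk)\big)$ with $|\bk|\le d$. For $f,g\in\KK((h))[[q]]$, we write $f\sim g$ if the coefficient of $h^d$ in $(f,g)$ lies in $V_d\otimes\KK$ for every $d\in\mathbb{Z}$. For vectors and matrices this is understood entrywise.
\end{dfn}

The functions $f_2,\dots,f_k$ form a basis of the polynomials in $(1-x)^{-1}$ of degree at most $k$ that vanish at $x=0$ and $x=\infty$. Also, $f_k(1/x)=(-1)^kf_k(x)$. Hence the harmonic product gives $V_dV_e\subset V_{d+e}$. Thus the pairs with $f\sim g$ form an $h$-adically complete ring, which contains $(c,\overline c)$ for $c\in\oo$. If $f\sim f$, then adding the two components shows that the coefficient of $h^d$ in $f$ lies in $\qmzv_{(d)}\otimes\KK$.

\begin{rem}\label{rem:specialize}
A finite-dimensional subspace of $\QQ[[q]]$ or $\QQ[[q]]^2$ is cut out by linear equations, each involving finitely many coefficients. Consider a series whose coefficients are polynomials in some variables. If it lies in such a subspace after extension of scalars, then so do all its specializations. The converse holds as soon as the specializations used are Zariski dense.
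\end{rem}

\begin{lem}\label{lem:expand}
Let $g(z)$ be a rational function that is finite at $z=\infty$ and whose denominator is a product of factors $1-cz$, with $c$ monomials in the other variables. Then
\[
 g(z)=g(\infty)+\sum_{j\ge1}g_j(1-z)^{-j},\qquad \nu(g_j)\ge\nu(g)+j .
\]
In particular, $g(\infty)=0$ implies $\nu(g(0))\ge\nu(g)+1$.
\end{lem}

\begin{proof}
If there are $e$ factors, the numerator is $\sum_{j=0}^eN_j(1-z)^{e-j}$ with $\nu(N_j)\ge\nu(g)+j$. Write $1-cz=(1-z)\big(c+\frac{1-c}{1-z}\big)$ and expand the inverses.
\end{proof}

\subsection{Removing the index $1$}

Let $\cU\coloneqq\QQ\langle\langle b_1,b_2,\dots\rangle\rangle$, completed with respect to the weight, where $b_j$ has weight $j$. Set
\[
 \sS(z)\coloneqq1+\sum_{j\ge1}\frac{b_j}{(1-z)^j},\qquad E\coloneqq\sS(0),\qquad y\coloneqq E-1 .
\]
Define a continuous algebra endomorphism $\theta$ of $\cU$ by $\theta(\sS(z))=E^{-1}\sS(1/z)$. Since $\theta(E)=E^{-1}$, it preserves the left ideal $\cU y$. The product
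$\Phi\coloneqq\sS(q)\sS(q^2)\sS(q^3)\cdots$
converges in $(\cU/\cU y)[[q]]$, and its coefficients are Bradley--Zhao sums.

The next proposition is the theorem of \cite{HMW} quoted above, in a form that records weight and parity. We include a proof. The idea of passing to modified finite sums that satisfy a recursion in the cutoff is taken from \cite{HMSW,HMW}.

\begin{prop}\label{prop:drop}
There are elements $A_{\bk}\in\cU$, with all terms of weight at least $|\bk|$ and with $A_\varnothing=1$, such that
\[
 \Phi\equiv\sum_{\bk}Z(\bk)A_{\bk},\qquad\theta(\Phi)\equiv\sum_{\bk}(-1)^{|\bk|}Z(\bk)A_{\bk}\pmod{\cU y}.
\]
\end{prop}

\begin{proof}
Put $C_w(z)\coloneqq(wE-z)/(w-z)$ and
\[
 \Phi_N\coloneqq\prod_{n=1}^{N-1}C_{q^N}(q^n)^{-1}\sS(q^n),
\]
with $n$ increasing from left to right. Modulo $q^{\lfloor N/2\rfloor}$, the $n$-th factor equals $\sS(q^n)$ for $n\le N/2$, and it is a series in $y$ with constant term $1$ for $n>N/2$. Hence $\Phi_N\to\Phi$ modulo $\cU y$.

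Let $t=(1-w)^{-1}$. Define a continuous substitution $f\mapsto f^w$ on $\cU$ by
\begin{equation}\label{eq:subst}
 b_j^w=b_j+(t-1)\sum_{i\ge0}t^i\,(b^w_{j+i}\,y-y^w\,b_{j+i}).
\end{equation}
This determines $b_j^w$ by induction on the weight, and the coefficient of $t^i$ in $b_j^w$ has weight at least $i+j$. We claim that
\begin{equation}\label{eq:refactor}
 \sS^w(z)\,(wE-z)=(wE^w-z)\,\sS(z).
\end{equation}
With $e_j=b_j^w-b_j$, equality of the coefficients of $(1-z)^{-j}$ for $j\ge1$ reads $(1-w)e_j=e_{j+1}+w(b_j^wy-y^wb_j)$. This follows from \eqref{eq:subst}. So the difference of the two sides is independent of $z$, and it vanishes at $z=0$.

By \eqref{eq:refactor} we have $(C_w^{-1}\sS)^w=\sS\, C_w^{-1}$. Since $C_w(z)=C_{qw}(qz)$, regrouping the factors gives
\[
 \Phi_{N+1}=\sK(q^N)\Phi_N,\qquad\text{where }\ \sK(w)f\coloneqq C_w(1)^{-1}f^w\,\sS(w).
\]
At $z=w$, equation \eqref{eq:refactor} says $y^w\sS(w)=\sS^w(w)y$. Thus $\sK(w)$ acts on $\cU/\cU y$. From \eqref{eq:subst} we get $f^0=f$ and $f^\infty=EfE^{-1}$. Therefore $\sK(0)f=fE$ and $\sK(\infty)f=fE^{-1}$, and both operators are the identity on $\cU/\cU y$. The coefficient of $t^i$ in $\sK(w)$ raises the weight by at least $i$. Consequently, on $\cU/\cU y$,
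\[
 \sK(w)=1+\sum_{k\ge2}f_k(w)\sK_k,
\]
where $\sK_k$ raises the weight by at least $k$.

Let $A_{\bk}$ be a lift of $\sK_{k_1}\cdots\sK_{k_r}1$ of weight at least $|\bk|$. Then $\Phi_N\equiv\sum Z_N(\bk)A_{\bk}$, where $Z_N(\bk)$ is the part of $Z(\bk)$ with $n_1<N$. This is an identity of rational functions of $q$. We have $\theta(C_w(z))=E^{-1}C_{1/w}(1/z)$, so $\theta(\Phi_N)$ is obtained from $\Phi_N$ by $q\mapsto1/q$. This substitution multiplies $Z_N(\bk)$ by $(-1)^{|\bk|}$. Letting $N\to\infty$ gives both formulas.
\end{proof}

\subsection{A criterion for difference equations}

Put $\gamma\coloneqq\prod_{n\ge1}(1-q^n)/(1-q_0q^n)$.

\begin{thm}\label{thm:criterion}
Let $e\in\mathbb{Z}$, and let $R(z),R^*(z)$ be square matrices over $\FF(z)$ such that
\begin{enumerate}[\rm(a)]
\item the entries of $R(z)$ have $\nu\ge0$ and have denominators as in Lemma~\ref{lem:expand},
\item $R(\infty)$ is the scalar matrix $q_0^e$,
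\item $\overline{R(0)}\,R^*(z)=q_0^e\,\overline{R(z)}$, where the bar also inverts $z$.
\end{enumerate}
Let $\psi(z),\psi^*(z)$ be column vectors over $\FF[z][[q]]$ satisfying
\[
 \psi(z)=R(qz)\psi(qz),\qquad\psi^*(z)=R^*(qz)\psi^*(qz).
\]
Then $\psi(0)\sim\psi^*(0)$ if and only if $\gamma^e\psi(1)\sim\gamma^e\psi^*(1)$.
\end{thm}

\begin{proof}
Let $g(z)=(1-z)/(1-q_0z)$, so that $\overline g=q_0g$. Multiplying $R,R^*$ by $g^e$ and $\psi,\psi^*$ by $\prod_{n\ge1}g(q^nz)^e$, we reduce to $e=0$.

By Lemma~\ref{lem:expand}, $R=\chi(\sS)$ for a homomorphism $\chi$ from $\cU$ to matrices over $\KK[[h]]$ with $\chi(b_j)=O(h^j)$. Let $\overline\chi$ be $\chi$ followed by $h\mapsto-h$. Condition (c) says that $R^*=\overline\chi(\theta(\sS))$. The equations at $z=0$ show that $\chi(y)\psi(0)=0$ and $\overline\chi(y)\psi^*(0)=0$. Iterating the equations and applying Proposition~\ref{prop:drop}, we obtain $\psi(1)=A\psi(0)$ and $\psi^*(1)=A^*\psi^*(0)$, where
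\[
 A=\sum_{\bk}Z(\bk)\chi(A_{\bk}),\qquad A^*=\sum_{\bk}(-1)^{|\bk|}Z(\bk)\overline\chi(A_{\bk}).
\]
As $\chi(A_{\bk})=O(h^{|\bk|})$, we have $A\sim A^*$. Both matrices are $1+O(h)$, so $A^{-1}\sim(A^*)^{-1}$ as well.
\end{proof}

\subsection{The uniform average}

For $u=1$ all the weights $\mathsf{w}_\lambda$ equal $1$. This case is the base of our induction.

\begin{prop}\label{prop:uniform}
For every partition $\mu$, we have $\langle D_\mu\rangle_1\sim\langle D_\mu\rangle_1$.
\end{prop}

\begin{proof}
Let $X,Y,\bm a,\bm e$ be the tensor products, over the parts $j$ of $\mu$, of
\[
 \begin{pmatrix}1&0\\1-q_2^j&q_2^j\end{pmatrix},\qquad\begin{pmatrix}q_1^j&0\\0&1\end{pmatrix},\qquad\begin{pmatrix}1\\1\end{pmatrix},\qquad\begin{pmatrix}0\\1\end{pmatrix}.
\]
Then $X\bm a=\bm a$, $\bm e^{\mathsf T}Y=\bm e^{\mathsf T}$, $\overline X=X^{-1}$ and $\overline Y=Y^{-1}$. With $n_i=\lambda_i-\lambda_{i+1}$, formula \eqref{eq:D} gives $D_\mu(\lambda)=\bm e^{\mathsf T}XY^{n_1}XY^{n_2}\cdots\bm a$. Since $|\lambda|=\sum in_i$, the average $\langle D_\mu\rangle_1$ is the value at $x=1$ of $(1-x)\bm e^{\mathsf T}\Theta(x)$, where
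\[
 \Theta(x)=\sum_{n\ge0}\Theta_nx^n\coloneqq(1-xY)^{-1}\prod_{i\ge1}\Big(X\,\frac{1-xq^i}{1-xq^iY}\Big)\bm a .
\]
In other words, $\langle D_\mu\rangle_1=\lim_n\bm e^{\mathsf T}\Theta_n$. The equation $(1-xY)\Theta(x)=(1-qx)X\Theta(qx)$ gives
\[
 \Theta_0=\bm a,\qquad\Theta_n=N(q^n)\Theta_{n-1},\qquad N(z)\coloneqq(1-zX)^{-1}(Y-zX).
\]
Thus $\langle D_\mu\rangle_1=\bm a^{\mathsf T}\psi(1)$, where $R=N^{\mathsf T}$ and $\psi(z)=R(qz)R(q^2z)\cdots\bm e$.

We have $N(z)=1+(1-zX)^{-1}(Y-1)$, and $X$ is conjugate over $\QQ$ to a diagonal matrix of monomials. So (a) and (b) of Theorem~\ref{thm:criterion} hold with $e=0$. Since $\overline{N(z)}=N(z)Y^{-1}=N(z)\overline{N(0)}$, condition (c) holds with $R^*=R$. Now apply the theorem with $\psi^*=\psi$ and $\psi(0)=\bm e$.
\end{proof}

\section{Shuffle algebra with poles}\label{sec:shuffle}

\subsection{The commutative shuffle algebra}

We first recall the algebra studied in \cite{FHHSY}. For symmetric rational functions $F,G$ in $a$ and $b$ variables, define the associative product
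\[
 F*G\coloneqq\sum_{\substack{I\sqcup J=\{1,\dots,a+b\}\\|I|=a}}F(w_I)G(w_J)\prod_{i\in I,\,j\in J}\zeta(w_j/w_i),\qquad\zeta(x)\coloneqq\frac{(x-q_0)(x-q_1)(x-q_2)}{(x-1)^3}.
\]
We have $\zeta(0)=\zeta(\infty)=1$, $\nu(\zeta)=0$ and $\overline\zeta=\zeta$. For a function $\rho$ of one variable, $F\rho$ means $F\cdot\prod_i\rho(w_i)$. Thus $(F*G)\rho=(F\rho)*(G\rho)$.

We call $F$ \emph{bounded} if, for every subset $I$, replacing $w_I$ by $\xi w_I$ gives a function with finite limits as $\xi\to0$ and $\xi\to\infty$. We say that $F$ satisfies the \emph{wheel condition} if it vanishes whenever three of its variables are $(x,q_1x,q_1q_2x)$ or $(x,q_2x,q_1q_2x)$.

Let $\cA_n$ be the $\FF$-space of bounded symmetric functions $f/\prod_{i<j}(w_i-w_j)^2$, with $f$ a polynomial in $w_1,\dots,w_n$, that satisfy the wheel condition. They are homogeneous of degree $0$.

\begin{thm}[{\cite[Theorem 1.5 and Section 2]{FHHSY}}]
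The algebra $\cA=\bigoplus_n\cA_n$ is commutative. It has the basis $\epsilon_\mu=\epsilon_{\mu_1}*\epsilon_{\mu_2}*\cdots$ indexed by partitions, where
\[
 \epsilon_n\coloneqq\prod_{1\le i<j\le n}\frac{(w_i-q_1w_j)(w_i-q_1^{-1}w_j)}{(w_i-w_j)^2}.
\]
\end{thm}

Define $P_j\in\cA_j$ by
\begin{equation}\label{eq:P}
 \sum_{n\ge0}\epsilon_nx^n=\exp_*\Big(\sum_{j\ge1}\frac{(-1)^{j-1}(1-q_2)^j}{j\,(1-q_2^j)}P_jx^j\Big),
\end{equation}
and put $P_\mu=P_{\mu_1}*P_{\mu_2}*\cdots$. Since $\nu(\epsilon_n)=0$ and $\overline{\epsilon_n}=\epsilon_n$, we have
\begin{equation}\label{eq:Pbar}
 \nu(P_j)\ge1-j,\qquad\overline{P_j}=(-1)^{j-1}P_j .
\end{equation}

\subsection{Bimodules}

We now allow poles. Shuffle bimodules with a pole were used in \cite{FJMM} to realize the Fock representation.

A \emph{pole datum} is a list $\Sigma=(p;s_1,\dots,s_k)$, where $p$ is a monomial in $q_1,q_2$ and the $s_j$ are distinct auxiliary parameters.

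\begin{dfn}
Let $\cB_n(\Sigma)$ be the $\FF$-space of bounded symmetric functions
\begin{equation}\label{eq:B}
 F=\frac{f(w_1,\dots,w_n)}{\prod_{i<j}(w_i-w_j)^2\prod_i(w_i-p)\prod_{i,j}(w_i-q_0s_j)}
\end{equation}
that satisfy the wheel condition and whose numerator $f$ is a polynomial with
\begin{equation}\label{eq:fock}
 f(s_j,q_0s_j,w_3,\dots,w_n)=0\qquad(1\le j\le k).
\end{equation}
Let $\cB_n^\circ(\Sigma)$ be the subspace of functions that tend to $0$ when any nonempty set of variables is scaled to $\infty$. Let $\cL_n(\Sigma)\coloneqq\{v\in\cB_n^\circ(\Sigma)\mid\nu(v)\ge-n\}$.
\end{dfn}

The numerators have bounded degree, and $\nu\big(\sum_a c_a(w-1)^a\big)=\min_a(\nu(c_a)+|a|)$. Hence $\cL_n(\Sigma)$ is a free $\oo$-module of finite rank. We always use a basis involving only $q_1,q_2,s_1,\dots,s_k$. It remains a basis when further parameters are adjoined.

A \emph{twist} for $\Sigma$ is a product $\rho$ of factors $(w-a)/(w-b)$, with $a,b$ monomials in $q_1,q_2,s_1,\dots,s_k$, that vanishes at each $s_j$ and has only simple poles, all among $p,q_0s_1,\dots,q_0s_k$.

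If $G\in\cA$ and $F\in\cB(\Sigma)$, then $G*F$ and $F*(G\rho)$ lie in $\cB(\Sigma)$. The only condition not checked as for $\cA$ is \eqref{eq:fock}, and it holds term by term. A term with $s_j$ and $q_0s_j$ both in $F$ vanishes by \eqref{eq:fock}. A term with $s_j$ in the left factor and $q_0s_j$ in the right factor vanishes because $\zeta(q_0)=0$. In the remaining terms, either $q_0s_j$ is an argument of $G$, which has no pole there, or $s_j$ is an argument of $G\rho$.

For $F\in\cB_n(\Sigma)$ define
\[
 \Delta F=\sum F'\otimes F''\coloneqq\sum_{a=0}^n\lim_{\xi\to\infty}F(\xi w_1,\dots,\xi w_a,w_{a+1},\dots,w_n)\in\cA\otimes\cB(\Sigma).
\]
Such a limit keeps the monomials of $f$ of extreme degree in the scaled variables. It follows that limits are again bounded, and that limits along nested sets of variables may be taken in any order. The map $\Delta$ is multiplicative for $*$, and $\Delta(F\rho)=\sum F'\otimes F''\rho$ whenever $\rho(\infty)=1$. It makes $\cA$ a Hopf algebra with $\Delta\epsilon_n=\sum_a\epsilon_a\otimes\epsilon_{n-a}$. In particular the $P_j$ are primitive. We denote the antipode by $\mathsf a$ and the augmentation ideal by $\cA_+$.

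For either of the two actions above, $\cB(\Sigma)$ is a Hopf module over $\cA$, and $\cB^\circ(\Sigma)$ is its space of coinvariants. By the fundamental theorem on Hopf modules, the maps
\[
 \pi_L(F)\coloneqq\sum\mathsf a(F')*F'',\qquad\pi_R(F)\coloneqq\sum F''*(\mathsf a(F')\rho)
\]
are projections onto $\cB^\circ(\Sigma)$, with kernels $\cA_+*\cB(\Sigma)$ and $\cB(\Sigma)*(\cA_+\rho)$. The bar preserves $\cB(\Sigma)$ and both kernels, because $\overline\rho$ is a constant multiple of $\rho$. We define semilinear maps on $\cB_n^\circ(\Sigma)$ by
\[
 \sigma_L(v)\coloneqq(-1)^n\pi_L(\overline v),\qquad\sigma(v)\coloneqq(-1)^n\pi_R(\overline v).
\]
They are needed only for the assertions on parity.

\subsection{The exchange operator}

Let $s$ be a new parameter, let $(\Sigma,s)$ be $\Sigma$ with $s$ appended, and put
\[
 r_s(w)\coloneqq\frac{w-s}{w-q_0s}.
\]
Then $\cB(\Sigma,s)$ contains both $\cB(\Sigma)$ and $\cB(\Sigma)r_s$. The following proof uses specialization along strings, as in \cite{FHHSY}.

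\begin{thm}\label{thm:decomposition}
Every $F\in\cB_n(\Sigma,s)$ has a unique expression
\begin{equation}\label{eq:decomposition}
 F=\sum_{|\mu|\le n}\epsilon_\mu*(F_\mu r_s),\qquad F_\mu\in\cB_{n-|\mu|}(\Sigma).
\end{equation}
It has the following properties.
\begin{enumerate}[\rm(i)]
\item $\nu(F_\mu)\ge\nu(F)$.
\item Suppose that $F\in\cB_n^\circ(\Sigma)$ does not involve $s$. Then the denominator of $F_\mu$ as a function of $s$ is a product of factors $s-c$, with $c$ monomials in the other parameters. As $s\to\infty$, we have $F_\varnothing\to q_0^nF$ and $F_\mu\to0$ for $\mu\ne\varnothing$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $x_j=sq_1^{j-1}$. For $1\le\ell\le n$, define
\begin{gather*}
 \phi(w)\coloneqq\frac{(w-x_0)(w-x_{\ell+1})\prod_{j=2}^{\ell}(w-q_2x_j)\prod_{j=1}^{\ell-1}(w-x_j/q_2)}{\prod_{j=1}^\ell(w-x_j)^2},\\
 \spec_\ell F\coloneqq\frac{F(x_1,\dots,x_\ell,w_1,\dots,w_{n-\ell})}{\prod_{1\le i<j\le\ell}\zeta(x_i/x_j)\,\prod_i\phi(w_i)} .
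\end{gather*}

\emph{Step 1.} For $v\in\cB(\Sigma)$ we claim that
\begin{equation}\label{eq:sp}
 \spec_\ell\big(\epsilon_\mu*(vr_s)\big)=\begin{cases}\epsilon_{(\mu_1-1,\dots,\mu_\ell-1)}*(v\,r_{q_2s})&\text{if $\mu$ has $\ell$ parts},\\0&\text{if $\mu$ has fewer parts}.\end{cases}
\end{equation}
Consider a nonzero term of the shuffle product. Since $r_s(x_1)=0$, the point $x_1$ is not in the last factor. Since $\zeta(q_1)=0$ and $\epsilon_a(x_j,x_{j+1},\dots)=0$, each $x_{j+1}$ lies in a factor strictly to the left of that of $x_j$. So $\mu$ has at least $\ell$ parts, and if it has exactly $\ell$, the positions of the $x_j$ are forced.

A variable $w$ in the same factor as $x_i$ then acquires the multiplier
\[
 \epsilon_2(w,x_i)\prod_{j>i}\zeta(w/x_j)\prod_{j<i}\zeta(x_j/w)=\phi(w).
\]
A variable in the last factor acquires $r_s(w)\prod_j\zeta(w/x_j)=\phi(w)r_{q_2s}(w)$. Both equalities follow by cancelling linear factors, using $q_0x_j=x_{j-1}/q_2$. This proves \eqref{eq:sp}. Uniqueness follows by induction on $n$, on applying $\spec_\ell$ for the largest number $\ell$ of parts that occurs.

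\emph{Step 2.} Say that $F$ has \emph{width} at most $\ell$ if $n\le\ell$ or $F(x_1,\dots,x_{\ell+1},\dots)=0$. We claim that in this case $\spec_\ell F$ lies in $\cB_{n-\ell}(\Sigma,q_2s)$ and has width at most $\ell$ with respect to $q_2s$.

Let $f$ be the numerator of $F$. The wheel condition, the bound on the width and \eqref{eq:fock} show that $f(x_1,\dots,x_\ell,w_1,\dots)$ is divisible by $\prod_i\varpi(w_i)$, where
\[
 \varpi(w)\coloneqq(w-q_0s)(w-x_{\ell+1})\prod_{j=2}^{\ell}(w-q_2x_j)\prod_{j=1}^{\ell-1}(w-x_j/q_2).
\]
So $\spec_\ell F$ has the form \eqref{eq:B}, with the pole $q_0s$ replaced by $x_0=q_0q_2s$. Its numerator $f'$ is a constant multiple of the quotient. Boundedness, the wheel condition and \eqref{eq:fock} at the $s_j$ are inherited from $F$. Condition \eqref{eq:fock} at $q_2s$ follows from the wheel $(x_0,x_1,q_2x_1)$, because $\varpi(x_0)\varpi(q_2x_1)\ne0$.

It remains to check the width, for which we may assume $n-\ell>\ell$. By the wheel condition, the polynomial $f(y_1,\dots,y_\ell,\tau x_1,\dots,\tau x_{\ell+1},\dots)$ is divisible by $\prod_{j=1}^\ell(y_j-\tau x_j/q_2)$. At $y_j=x_j$ it therefore vanishes to order at least $\ell$ at $\tau=q_2$. The product $\prod_{j=1}^{\ell+1}\varpi(\tau x_j)$ vanishes there to order exactly $\ell-1$. Hence $f'(q_2x_1,\dots,q_2x_{\ell+1},\dots)=0$.

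\emph{Step 3.} We show that a function of width at most $\ell$ has an expression \eqref{eq:decomposition} in which every $\mu$ has at most $\ell$ parts. We use induction on $n$ and then on $\ell\le n$. If $\ell=0$, take $F_\varnothing=Fr_s^{-1}$. If $\ell\ge1$, decompose $\spec_\ell F$ by Step 2 and induction. By \eqref{eq:sp}, this defines $F_\mu$ for the partitions with exactly $\ell$ parts, in such a way that $F-\sum\epsilon_\mu*(F_\mu r_s)$ has width at most $\ell-1$. This proves existence.

\emph{Step 4.} The algorithm of Step 3 uses only sums, the maps $v\mapsto\epsilon_\mu*(vr_s)$, division by $r_s$, and $\spec_\ell$. In $\spec_\ell$, each linear factor of the denominator of \eqref{eq:B} remains a difference of distinct monomials, while $\nu$ of the numerator cannot decrease. All other multipliers have $\nu=0$. This proves (i). It also shows that the only denominators in $s$ are powers of $s$ and factors $s-c$.

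Now scale $s$, together with a possibly empty set of the $w_i$, by $\xi$. Consider the following two properties of a function: it stays finite as $\xi\to0$ under all these scalings; it tends to $0$ as $\xi\to\infty$ under all these scalings. Each operation of the algorithm preserves each property. For $\spec_\ell$, scale the specialized variables along with $s$; every factor of the denominator then has the same order in $\xi$ before and after specialization.

The function $F$ in (ii) has the first property, so $F_\mu$ has no pole at $s=0$. The function $F-q_0^nFr_s$ has the second property. This gives the limits in (ii).
\end{proof}

\begin{dfn}
For a twist $\rho$ for $\Sigma$, the \emph{exchange operator} $T_s\colon\cB(\Sigma,s)\to\cB(\Sigma)$ is
\[
 T_s(F)\coloneqq\sum_\mu F_\mu*(\epsilon_\mu\rho).
\]
\end{dfn}

\begin{prop}\label{prop:T}
The operator $T_s$ maps $\cL_n(\Sigma,s)$ into $\cL_n(\Sigma)$. On $\cB_n^\circ(\Sigma,s)$ we have
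\begin{equation}\label{eq:Tsigma}
 T_s\,\sigma_L=q_0^n\,\sigma\,T_s .
\end{equation}
Its restriction to $\cB_n^\circ(\Sigma)$ is regular at $s=0$ and $s=\infty$, and satisfies
\begin{equation}\label{eq:Tinfty}
 T_\infty=q_0^n,\qquad T_s\,\sigma\,T_0=q_0^n\,\sigma\,T_s .
\end{equation}
\end{prop}

\begin{proof}
Give $\cA\otimes\cB(\Sigma)$ the diagonal coaction. Since $\cA$ is commutative and $r_s(\infty)=\rho(\infty)=1$, both $G\otimes v\mapsto G*(vr_s)$ and $G\otimes v\mapsto v*(G\rho)$ are maps of comodules. The first is bijective, so $T_s$ is a map of comodules. Hence it preserves coinvariants, and the first assertion follows from Theorem~\ref{thm:decomposition}~(i).

For $F\in\cB_n^\circ(\Sigma,s)$ we thus have $T_sF=\pi_R(T_sF)=\pi_R(F_\varnothing)$. The map $F\mapsto F_\varnothing$ vanishes on $\ker\pi_L$. Since $\overline{r_s}=q_0r_s$, we also have $(\overline F)_\varnothing=q_0^n\overline{F_\varnothing}$. Therefore
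\[
 T_s\pi_L(\overline F)=\pi_R\big((\overline F)_\varnothing\big)=q_0^n\pi_R(\overline{F_\varnothing})=q_0^n\pi_R(\overline{T_sF}),
\]
which is \eqref{eq:Tsigma}.

Theorem~\ref{thm:decomposition}~(ii) gives the regularity and $T_\infty=q_0^n$. Apply \eqref{eq:Tsigma} to an element not involving $s$, and let $s\to\infty$. As $\sigma$ inverts $s$, we get $\sigma_L=\sigma T_0$. Substituting this into \eqref{eq:Tsigma} completes the proof.
\end{proof}

We will use Theorem~\ref{thm:criterion} in the following form.

\begin{prop}\label{prop:transfer}
Let $c$ be a monomial and $e\in\mathbb{Z}$. Let $v\mapsto\psi_v(z)$ be a linear map from $\cB_n^\circ(\Sigma)$ to $\FF[z][[q]]$ such that
\[
 \psi_v(z)=q_0^{\,e-n}\,\psi_{T_{qcz}v}(qz)
\]
for the basis elements $v$ of $\cL_n(\Sigma)$. Let $a,b\in\FF[[q]]$. Then $a\psi_v(0)\sim b\psi_{\sigma v}(0)$ holds for all $v\in\cL_n(\Sigma)$ if and only if $\gamma^ea\psi_v(1)\sim\gamma^eb\psi_{\sigma v}(1)$ holds for all $v\in\cL_n(\Sigma)$.
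\end{prop}

\begin{proof}
By semilinearity it suffices to consider the basis $(v_i)$. Define $R$ by $q_0^{e-n}T_{cz}v_i=\sum_jR_{ij}(z)v_j$. It satisfies (a) and (b) of Theorem~\ref{thm:criterion}, by Theorem~\ref{thm:decomposition} and Proposition~\ref{prop:T}. By Lemma~\ref{lem:expand}, $R(0)$ is invertible, so we may define $R^*$ by (c). Then \eqref{eq:Tinfty} says that $q_0^{e-n}T_{cz}\sigma v_i=\sum_jR^*_{ij}(z)\sigma v_j$. Apply Theorem~\ref{thm:criterion} to the vectors $(a\psi_{v_i})_i$ and $(b\psi_{\sigma v_i})_i$.
\end{proof}

\subsection{The limit at the origin}

For $F\in\cB_n(\Sigma)$ put $F^0\coloneqq\lim_{\xi\to0}F(\xi w)\in\cA_n$.

\begin{lem}\label{lem:origin}
\begin{enumerate}[\rm(i)]
\item Let $v\in\cL_n(\Sigma)$, and write $v^0=\sum_\mu c_\mu P_\mu$. Then $c_\mu\in\oo$, and
\[
 (\sigma v)^0=\rho(0)^n\sum_\mu\overline{c_\mu}\,P_\mu .
\]
\item Let $\Sigma=(1)$, that is, $p=1$ and $k=0$. For each partition $\mu$ of $n$, there is $v\in\cL_n(\Sigma)$ with $v^0=P_\mu$.
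\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\mu$ have $\ell$ parts. Divide the variables into groups of sizes $\mu_1,\dots,\mu_\ell$, and scale the groups to $0$ one after another. At each stage, the function still tends to $0$ when the next group is scaled to $\infty$. So each limit raises $\nu$ by at least $1$, by Lemma~\ref{lem:expand}. The final result $H\in\cA_{\mu_1}\otimes\dots\otimes\cA_{\mu_\ell}$ is a component of the iterated coproduct of $v^0$, and $\nu(H)\ge\ell-n$.

By Theorem~\ref{thm:decomposition}~(i), the coefficients of any $G\in\cA_j$ in the basis $(\epsilon_\lambda)$ have valuation at least $\nu(G)$. Apply this to each tensor factor in turn, treating the other variables as parameters. It shows that the coefficient of $\epsilon_{\mu_1}\otimes\dots\otimes\epsilon_{\mu_\ell}$ in $H$ has valuation at least $\ell-n$. Since the $P_j$ are primitive, \eqref{eq:P} shows that this coefficient is a nonzero rational multiple of
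\[
 c_\mu\prod_{i=1}^\ell\frac{1-q_2^{\mu_i}}{(1-q_2)^{\mu_i}} .
\]
Hence $\nu(c_\mu)\ge0$.

The function $\overline v$ vanishes when a nonempty set of variables is scaled to $0$. So only the term $\overline{v^0}\otimes1$ of $\Delta\overline v$ contributes to $(\pi_R\overline v)^0$. Thus $(\sigma v)^0=(-1)^n\rho(0)^n\mathsf a(\overline{v^0})$. By \eqref{eq:Pbar} we have $\mathsf a(\overline{P_\mu})=(-1)^nP_\mu$, which gives the formula.

(ii) Let $g(w)=(w-q_1)/(w-1)$ and $v_j=(P_jg-P_j)/(q_1^j-1)$. As $P_j$ is primitive, $v_j$ is coinvariant. Moreover $\nu(v_j)\ge-j$ and $v_j^0=P_j$. Take $v=v_{\mu_1}*v_{\mu_2}*\cdots$.
\end{proof}

\section{Tautological averages in $K$-theory}\label{sec:K}

Throughout this section we fix an integer $\kappa\ge2$ and put
\[
 u=q_0^\kappa,\qquad p=q_0/u,\qquad M=(1-q_1)(1-q_2).
\]

\subsection{Contour integrals}

Let $\Omega$ be the plethystic exponential, so that $\Omega[\sum a_i-\sum b_j]=\prod(1-b_j)/\prod(1-a_i)$ for monomials $a_i,b_j$. For integer combinations $\alpha,\beta$ of monomials, put $\phi_\alpha(w)\coloneqq\Omega[\alpha/w]$ and $\phi^\beta(w)\coloneqq\Omega[\beta w]$. Let $W=\sum w_i$ and $\overline W=\sum w_i^{-1}$, and let
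\[
 \delta(w)\coloneqq\prod_{i<j}\frac{\Omega[-Mw_j/w_i]}{\zeta(w_j/w_i)}=\prod_{i<j}\frac{(w_i-w_j)^4}{\prod_{c=1,2}(w_i-q_cw_j)(w_i-q_c^{-1}w_j)} .
\]
Take $0<q_1,q_2<1$ and a radius $\varrho$ with $u^{-1}<\varrho<p$. All integrals are taken over $|w_1|=\dots=|w_n|=\varrho$, with respect to the Haar probability measure. For a symmetric function $F$ with double poles on the diagonals and further poles at monomials off the contour, define
\[
 I(F;\alpha,\beta)\coloneqq\frac1{n!}\oint F\,\delta\;\Omega\Big[\frac q{1-q}\big(\alpha\overline W+\beta W-MW\overline W\big)\Big]
\]
for small $|q|$. By iterated residues, each Taylor coefficient in $q$ is a rational function of the parameters. We regard $I$ as an element of $\FF[[q]]$.

\begin{lem}\label{lem:trace}
Let $\alpha_*=u^{-1}-1$ and $\beta_*=p^{-1}-1$. For every partition $\mu$, we have
\[
 \langle D_\mu\rangle_u=I(P_\mu\phi^{\beta_*};\alpha_*,\beta_*),\qquad\langle D_\mu\rangle_1=I(P_\mu;0,0).
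\]
\end{lem}

\begin{proof}
On symmetric functions in an alphabet $X$, let $\tau_A$ be the operator $f[X]\mapsto f[X+A]$. We use two known facts about the modified Macdonald polynomials $\widetilde H_\lambda[X;q_1,q_2]$.

First, the assignment
\[
 \cO(G)\coloneqq\frac1{n!}\oint G\,\delta\;\Omega[-WX]\,\tau_{M\overline W}\qquad(G\in\cA_n)
\]
is an algebra homomorphism, and $\cO(\epsilon_n)$ acts on $\widetilde H_\lambda$ by $(1-q_2)^ne_n(q_1^{\lambda_1},q_1^{\lambda_2}q_2,q_1^{\lambda_3}q_2^2,\dots)$. This is the free field formula for the Macdonald operators (\cite{Sh}, \cite[Sections 1.3 and 3]{FHHSY}), with $(q,t)=(q_1,q_2^{-1})$ and $X$ replaced by $X/(q_2-1)$. By \eqref{eq:D} and \eqref{eq:P}, the operator $\cO(P_\mu)$ has the eigenvalue $D_\mu(\lambda)$.

Second, the operator $\Gamma=\Omega[\alpha_*X/M]\,\tau_{-\beta_*}$ has the diagonal entries $\mathsf{w}_\lambda$ in the basis $\widetilde H_\lambda$. This is due to Carlsson, Nekrasov and Okounkov \cite{CNO}; see \cite[Section 3]{CRV} for this normalization.

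Hence $\langle D_\mu\rangle_u=\tr(q^{\deg}\Gamma\,\cO(P_\mu))/\tr(q^{\deg}\Gamma)$. The first formula now follows from the standard identities
\[
 \tau_A\,\Omega[CX]=\Omega[CA]\,\Omega[CX]\,\tau_A,\qquad\tr\big(q^{\deg}\Omega[CX]\tau_A\big)=\Omega\Big[\frac q{1-q}(1+CA)\Big].
\]
The second formula is obtained in the same way, with $\Gamma$ omitted.
\end{proof}

\begin{lem}\label{lem:cyclic}
Suppose that the poles of $\phi_\alpha$ are inside the contour and those of $\phi^\beta$ are outside. Then for $G\in\cA$ we have
\[
 I\big((G\phi_\alpha)*F;\alpha,\beta\big)=I\big(F*(G\phi^\beta);\alpha,\beta\big).
\]
\end{lem}

\begin{proof}
By symmetry, it suffices to compare the terms in which $G$ has the variables $w_A$ and $F$ has the variables $w_B$, for one decomposition $A\sqcup B$. On the left-hand side, replace $w_A$ by $\xi w_A$. The only factor of the integrand that depends on $\xi$ is
\[
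 \Omega\Big[\frac{\xi^{-1}}{1-q}\,\overline W_A(\alpha-MW_B)+\frac{q\xi}{1-q}\,W_A(\beta-M\overline W_B)\Big].
\]
It is holomorphic for $1\le|\xi|\le|q|^{-1}$, so the integral does not depend on $\xi$. At $\xi=q^{-1}$ we obtain the right-hand side.
\end{proof}

\subsection{The case $\beta=0$}

Let $s_1,\dots,s_\kappa$ be auxiliary parameters, taken small in the integrals. For $0\le j\le\kappa$ put
\[
 \Sigma_j=(p;s_1,\dots,s_j),\qquad\rho_j=r_{s_1}\cdots r_{s_j},\qquad\alpha_j=(1-q_0)(s_1+\dots+s_j).
\]
We use $\rho_j$ as the twist for $\Sigma_j$. Note that $\phi_{\alpha_j}=\rho_j^{-1}$. For $F\in\cB(\Sigma_j)$, define
\[
 J_j(F)\coloneqq I(F\rho_j^{-1};\alpha_j,0).
\]

\begin{prop}\label{prop:J}
For $0\le j\le\kappa$ and $F\in\cL_n(\Sigma_j)$, we have
\[
 \gamma^{jn}J_j(F)\sim q_0^{-jn}\gamma^{jn}J_j(\sigma F).
\]
\end{prop}

\begin{proof}
Let $j=0$. The pole $p$ is outside the contour, so shrinking the contour gives $J_0(F)=I(F^0;0,0)$. The assertion follows from Lemma~\ref{lem:origin}~(i), Lemma~\ref{lem:trace} and Proposition~\ref{prop:uniform}.

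Let $j\ge1$ and $s=s_j$. For $v\in\cB_n(\Sigma_{j-1})$ put
\[
 \psi_v(z)\coloneqq I\big(v\rho_{j-1}^{-1};\alpha_{j-1}+(1-q_0)zs,0\big)\in\FF[z][[q]].
\]
Then $\psi_v(0)=J_{j-1}(v)$. By \eqref{eq:decomposition}, for $F\in\cB_n(\Sigma_j)$ we have $F\rho_j^{-1}=\sum_\mu(\epsilon_\mu\phi_{\alpha_j})*(F_\mu\rho_{j-1}^{-1})$. So Lemma~\ref{lem:cyclic} gives
\begin{equation}\label{eq:JT}
 J_j(F)=\psi_{T_sF}(1).
\end{equation}
If $v$ does not involve $s$, then $\psi_v(z)$ has the same integrand as $J_j(v)$ with $s$ replaced by $qzs$. Hence \eqref{eq:JT} yields
\[
 \psi_v(z)=\psi_{T_{qsz}v}(qz).
\]
By the induction hypothesis and Proposition~\ref{prop:transfer} with $e=n$, we obtain
\begin{equation}\label{eq:step}
 \gamma^{jn}\psi_v(1)\sim q_0^{-(j-1)n}\gamma^{jn}\psi_{\sigma v}(1)\qquad(v\in\cL_n(\Sigma_{j-1})).
\end{equation}

Lemma~\ref{lem:cyclic} also gives $J_j(G*F)=J_j(F*(G\rho_j))$ for $G\in\cA$. Therefore $J_j(\sigma F)=J_j(\sigma_LF)$ for $F\in\cL_n(\Sigma_j)$. By \eqref{eq:JT} and \eqref{eq:Tsigma}, this equals $q_0^n\psi_{\sigma T_sF}(1)$. The assertion is now \eqref{eq:step} for $v=T_sF$.
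\end{proof}

\subsection{Proof of Main Theorem~\ref{main:K}}

One further difference equation connects $\beta=0$ with $\beta=\beta_*$. We use the pole datum $\Sigma=(1)$ with the twist $\rho(w)=(w-p)/(w-1)$. Directly from the definitions,
\begin{equation}\label{eq:rho}
 \phi^{\beta_*}(w)=\frac p{\rho(w)},\qquad r_{1/u}(w)\phi_{\alpha_*}(w)=\frac1{\rho(w)},\qquad\phi^{(1-z)\beta_*}(w)=\frac{\rho(zw)}{\rho(w)} .
\end{equation}
For $v\in\cB_n(\Sigma)$ and $|z|\le1$, let $v^{[z]}(w)\coloneqq v(zw)$ and
\[
 \psi_v(z)\coloneqq I\big(v^{[z]}\rho^{-1};\alpha_*,(1-z)\beta_*\big).
\]
The poles $1/z$ and $p$ are outside the contour. Expanding in positive powers of the $w_i$, and keeping the terms of total degree $0$, shows that $\psi_v(z)\in\FF[z][[q]]$.

\begin{lem}\label{lem:last}
We have $\psi_v(z)=p^{-n}\,\psi_{T_{qz/u}v}(qz)$.
\end{lem}

\begin{proof}
The part of the integrand of $p^n\psi_v(z)$ that is not homogeneous of degree $0$ is
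\[
 v(zw)\;\Omega\Big[\frac{q\alpha_*\overline W+\beta_*W-qz\beta_*W}{1-q}\Big].
\]
It has no poles for $|q|\varrho\le|w_i|\le\varrho$. Substituting $qw$ for $w$, we obtain
\[
 p^n\psi_v(z)=I\big(v^{[qz]}\phi_{\alpha_*};\alpha_*,(1-qz)\beta_*\big).
\]
Next, apply \eqref{eq:decomposition} to $v$ with $s=z/u$. Since $r_s(zw)=r_{1/u}(w)$, equation \eqref{eq:rho} gives $v^{[z]}\phi_{\alpha_*}=\sum_\mu(\epsilon_\mu\phi_{\alpha_*})*(v_\mu^{[z]}\rho^{-1})$. By Lemma~\ref{lem:cyclic} and \eqref{eq:rho},
\[
 I\big(v^{[z]}\phi_{\alpha_*};\alpha_*,(1-z)\beta_*\big)=\psi_{T_{z/u}v}(z).
\]
Replacing $z$ by $qz$ in the last formula proves the lemma.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main:K}]
Let $v\in\cL_n(\Sigma)$ and $g=\rho_\kappa/\rho$. Then $vg\in\cL_n(\Sigma_\kappa)$. We have $g(\infty)=1$, $\overline g=q_0g$ and $\rho g=\rho_\kappa$. Hence $\sigma(vg)=q_0^n(\sigma v)g$, where the two maps $\sigma$ are formed with the twists $\rho_\kappa$ and $\rho$, respectively. Since $q_0^{1-\kappa}=p$, Proposition~\ref{prop:J} gives
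\[
 \gamma^{\kappa n}I(v\rho^{-1};\alpha_\kappa,0)\sim p^n\gamma^{\kappa n}I\big((\sigma v)\rho^{-1};\alpha_\kappa,0\big).
\]
The coefficients in $q$ on both sides are polynomials in $s_1,\dots,s_\kappa$. By Remark~\ref{rem:specialize}, applied to each power of $h$, we may specialize $s_j=q_0^{j-1}/u$. Then $\alpha_\kappa$ becomes $\alpha_*$, and we obtain
\[
 \gamma^{\kappa n}\psi_v(1)\sim p^n\gamma^{\kappa n}\psi_{\sigma v}(1).
\]
By Lemma~\ref{lem:last}, Proposition~\ref{prop:transfer} applies with $e=\kappa n$. It gives $\psi_v(0)\sim p^n\psi_{\sigma v}(0)$ for all $v\in\cL_n(\Sigma)$.

By Lemma~\ref{lem:origin}, we can choose $v$ with $v^0=P_\mu$, and then $(\sigma v)^0=p^nP_\mu$. By Lemma~\ref{lem:trace} and \eqref{eq:rho}, the last relation reads $p^{-n}\langle D_\mu\rangle_u\sim p^n\langle D_\mu\rangle_u$. Multiplying by $p^n\sim p^{-n}$, we conclude that
\[
 \langle D_\mu\rangle_u\sim\langle D_\mu\rangle_u .
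\]
This proves the theorem for $m=-\kappa(t_1+t_2)$ and every $\kappa\ge2$. For general $m$, the coefficient of each $h^dq^N$ in $\langle D_\mu\rangle_u$ is a polynomial in $m$ over $\QQ(t_1,t_2)$. So the general case follows from Remark~\ref{rem:specialize}.
\end{proof}

\begin{ex}\label{ex:one}
For $n=1$, the module $\cL_1(\Sigma)$ is generated by $v=1/(1-w)$, and $T_sv=\frac{p-q_0s}{1-s}v$. Lemma~\ref{lem:last} and a residue at $w=p$ give, respectively,
\[
 p\,\psi_v(1)=\langle D_1\rangle_u\prod_{i\ge1}\frac{1-q^i}{1-u^{-1}q^i},\qquad
 p\,\psi_v(1)=\prod_{i\ge1}\frac{(1-q^i)(1-uq_1q_2q^i)}{(1-q_1q^i)(1-q_2q^i)} .
\]
This recovers the formula in Example~\ref{ex:D1}.
\end{ex}

\section{Tautological integrals in cohomology}\label{sec:H}

\subsection{The affine plane}

Let $S=\CC^2$. Give the coordinate functions the weights $t_1,t_2$, and let $\cM$ be the character of weight $-m$. For $L=K_S^{1/2}$, the class $\ch_d(L^{[n]})$ restricts at the fixed point $\lambda$ to
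\[
 \ch_d(\lambda)=\frac1{d!}\sum_{(i,c)\in\lambda}\Big(\big(c-\tfrac12\big)t_1+\big(i-\tfrac12\big)t_2\Big)^d .
\]
By localization, $\langle\ch_{d_1}\cdots\ch_{d_N}\rangle'$ is the value at $h=0$ of $\langle\ch_{d_1}\cdots\ch_{d_N}\rangle_u$.

\begin{prop}\label{prop:plane}
Main Theorem~\ref{main:H} holds for $S=\CC^2$, with independent weights for the two coordinates and the line bundles.
\end{prop}

\begin{proof}
By \eqref{eq:D}, we have
\[
 1-D_j=4\sinh(jht_1/2)\sinh(jht_2/2)\sum_{d\ge0}(jh)^d\ch_d .
\]
The prefactor is $h^2$ times an invertible even series in $h$. Let $j_1,\dots,j_N\ge1$. By Main Theorem~\ref{main:K}, the coefficient of $h^e$ in
\[
 \sum_{d_1,\dots,d_N\ge0}(j_1h)^{d_1}\cdots(j_Nh)^{d_N}\langle\ch_{d_1}\cdots\ch_{d_N}\rangle_u
\]
lies in $\qmzv_{(e+2N)}\otimes\QQ(t_1,t_2)[m]$. This coefficient is a polynomial in $j_1,\dots,j_N$, so each coefficient of the polynomial lies in the same space. For $\sum d_i=e$, the coefficient of $\prod j_i^{d_i}$ is $\langle\ch_{d_1}\cdots\ch_{d_N}\rangle'$. This proves (ii).

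Twisting $L_i$ by a character of weight $l$ replaces $\ch_d$ by $\sum_al^a\ch_{d-a}/a!$. This gives (i).
\end{proof}

\subsection{Proof of Main Theorem~\ref{main:H}}

We pass to general surfaces by the recursion of \cite{EGL}. Below, $\omega$ runs over the monomials in $c_1(S),c_2(S),c_1(\cM),c_1(L_1),\dots,c_1(L_N)$, and $S$ need not be connected.

\begin{lem}\label{lem:universal}
Each coefficient of $\langle\ch_{d_1}^{L_1}\cdots\ch_{d_N}^{L_N}\rangle$ is a polynomial in the integrals $\int_S\omega$. This polynomial has rational coefficients and does not depend on $S$, $G$ or the line bundles.
\end{lem}

\begin{proof}
The recursion in \cite[Sections 1--3]{EGL} is written for projective surfaces and the untwisted tangent bundle. We recall it to explain why it applies here. The nested Hilbert scheme has proper equivariant maps
\[
 a\colon S^{[n,n+1]}\to S^{[n+1]},\qquad b\colon S^{[n,n+1]}=\mathbb{P}(\mathcal{I}_n)\to S^{[n]}\times S,
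\]
where $\mathcal{I}_n$ is the universal ideal. If $\xi$ is the tautological line bundle, then $a_*1=n+1$ and $b_*c_1(\xi)^i=(-1)^ic_i(-\mathcal{I}_n)$. Omitting pullbacks, we have $\mathcal{I}_{n+1}=\mathcal{I}_n-\xi\,\cO_\Delta$ in $K$-theory. This implies
\begin{align*}
 L^{[n+1]}&=L^{[n]}+\xi L,\\
 \mathcal{T}_{n+1}(\cM)&=\mathcal{T}_n(\cM)+\cM\big(\xi\,\mathcal{I}_n^\vee+\xi^{-1}\mathcal{I}_nK_S^{-1}-1+T_S-K_S^{-1}\big).
\end{align*}
These identities are equivariant and do not use properness of $S$. Integrals defined by localization commute with proper pushforward.

Pulling back by $a$ and pushing forward by $b$ repeatedly, we express an integral over $S^{[n]}$ as the integral over $S^n$ of a universal polynomial. Its variables are the Chern classes of $T_S,\cM,L_i$ on the factors and of the sheaves $\cO_\Delta$ on pairs of factors. Finally, $\ch\cO_\Delta=\Delta_*\operatorname{td}(S)^{-1}$ and $\Delta^*\Delta_*1=c_2(S)$. So this integral is a universal polynomial in the $\int_S\omega$.
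\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main:H}]
Define the connected series $\langle\,\cdot\,\rangle^\circ$ recursively by
\begin{equation}\label{eq:connected}
 \Big\langle\prod_{i=1}^N\ch_{d_i}^{L_i}\Big\rangle'=\sum_{\Pi}\prod_{B\in\Pi}\Big\langle\prod_{i\in B}\ch_{d_i}^{L_i}\Big\rangle^\circ,
\end{equation}
where $\Pi$ runs over the set partitions of $\{1,\dots,N\}$. The spaces $\qmzv_{\le d}$ and $\qmzv_{(d)}$ are compatible with products. So the theorem for a given surface is equivalent to the same statements for its connected series.

By Lemma~\ref{lem:universal}, each coefficient of a connected series is a universal polynomial in finitely many $\int_S\omega$. Connected series are additive under disjoint unions of surfaces. For $S=\CC^2$ with independent weights, the functions $\int_S\omega=\omega/(t_1t_2)$ are linearly independent. Hence their values on disjoint unions of planes form a semigroup that spans the ambient vector space, and such a semigroup is Zariski dense. It follows that the universal polynomials are additive, hence linear. Comparing degrees on the plane, we obtain
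\[
 \Big\langle\prod_{i=1}^N\ch_{d_i}^{L_i}\Big\rangle^\circ=\sum_{\deg\omega=2+\sum d_i}a_\omega(q)\int_S\omega,
\]
a finite sum with series $a_\omega(q)\in\QQ[[q]]$ that do not depend on $S$.

Proposition~\ref{prop:plane} and the linear independence show that $a_\omega\in\qmzv_{\le d}$. This proves (i). For (ii), substitute $c_1(L_i)=-c_1(S)/2$ in $\sum a_\omega\omega$. The monomials in $c_1(S),c_2(S),c_1(\cM)$ are still linearly independent on the plane. By Proposition~\ref{prop:plane}, their coefficients lie in $\qmzv_{(d)}$.
\end{proof}

\end{document}
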